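# Length-bounded homology and finiteness properties of S-arithmetic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n$, we determine which $S$-arithmetic groups over number fields, and which finitely generated solvable subgroups of $GL_r(\mathbb Q)$, are of type $F_n$. The criterion is a convexity condition on the weights in the homology of a nilpotent Lie algebra.

**Contents**

- Introduction
- 1\. Length-bounded homology
  - 1.1 Basic constructions
  - 1.2 The Serre spectral sequence
  - 1.3 Analysis of the action on homology
- 2\. Finiteness properties
  - 2.1 Vanishing of the obstruction
  - 2.2 Non-vanishing of the obstruction
  - 2.3 Compactness properties and discrete groups
  - 2.4 Examples and a question
- Appendix. Compactness properties

## Introduction

A group is of type $F_n$ if it has a classifying space with finite $n$-skeleton, and $FP_n$ is the corresponding homological condition. Let $\Gamma$ be an $S$-arithmetic subgroup of a linear algebraic group over a number field. When the algebraic group is reductive, $\Gamma$ is of type $F_n$ for all $n$ [BS]. Otherwise it need not be, and it is an old problem to decide when it is.

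Kneser [Kn] reduced the cases $n\le2$ to questions about $p$-adic groups, and Abels [Ab] solved the case $n=2$. Tiemeyer [T] extended the reduction to all $n$. What remains is a problem about split solvable $p$-adic groups. For $n\ge3$ it has been solved for metabelian groups, through Åberg's work [Å] on the invariant of Bieri and Strebel [BSt], and for families of triangular matrix groups ([AB], [W], [SR]). We know of no earlier general criterion.

Let $\mathfrak u$ be a nilpotent Lie algebra graded by a real vector space, and let $\Omega_j$ be the set of weights occurring in $H_j(\mathfrak u)$. We consider the following condition.

**$(T_n)$** *There is no relation*
$$w+\lambda_1\alpha_1+\dots+\lambda_k\alpha_k=0 \tag{0.1}$$
*with $w\in\Omega_j$, $\alpha_i\in\Omega_1$, $\lambda_i>0$, where $j\ge1$, $k\ge0$ and $j+k\le n$.*

The case $j=1$ is the $n$-tameness condition of [Å]. The case $k=0$ says that zero is not a weight of $H_1,\dots,H_n$. For $n=2$ these are the only cases, and they are Abels' two conditions. From $n=3$ on there are mixed relations as well, and section 2.4 shows that they cannot be omitted.

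Our method has a parallel in Ogle's work on polynomially bounded cohomology [O, §1.1]; see [Me] and [SW] for related developments. Ogle restricts cochains by means of a length function, gives the kernel of an extension the length induced from the ambient group, and compares the restricted and unrestricted theories through a map of Serre spectral sequences. This is effective when the restricted theory of the kernel can be identified. We restrict chains, with a uniform bound in place of a polynomial one, and use a family of lengths parametrized by a Euclidean space. The difference between the two homologies of the kernel is then its Lie algebra homology modulo a lattice, up to a finite group.

Section 1.1 defines the complexes, and section 1.2 constructs the spectral sequence. In section 1.3 we show that homology in low degrees is built from modules over quotients whose weights span a space of low dimension. Sections 2.1 and 2.2 apply the spectral sequence to such quotients. In terms of the properties $C_n$ and $CP_n$, which extend $F_n$ and $FP_n$ to locally compact groups, the result is

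**Theorem A.** *Let $U$ be a finite product of unipotent $p$-adic groups, graded and acted on by $A=\mathbb Z^d$ as in Definition 1.1.1. For $n\ge1$ the following are equivalent: $U\rtimes A$ is of type $C_n$; it is of type $CP_n$; the Lie algebra of $U$ satisfies $(T_n)$.*

In section 2.3 we deduce the solution of the problem above.

**Theorem B.** *Let $\Gamma$ be an $S$-arithmetic subgroup of a linear algebraic group $\mathbf G$ over a number field $K$. For each finite place $v\in S$, lying over $p$, let $\mathbf U_v\rtimes\mathbf T_v$ be a maximal connected $K_v$-split solvable subgroup of $\mathbf G$. Regard $\mathfrak u_v=\operatorname{Lie}\mathbf U_v(K_v)$ as a Lie algebra over $\mathbb Q_p$, graded by the characters of $\mathbf T_v$. Then $\Gamma$ is of type $F_n$ iff it is of type $FP_n$ iff every $\mathfrak u_v$ satisfies $(T_n)$.*

Arithmeticity is not essential. Let $\Gamma\subset GL_r(\mathbb Q)$ be finitely generated and solvable. After passing to finite index, it has a unipotent normal subgroup $N$ with $\Gamma/N$ free abelian. Let $\mathfrak n$ be the rational Lie algebra of $N$. The *weights* of a $\Gamma$-module over $\mathbb Q_p$ which is triangularizable over $\overline{\mathbb Q}_p$ are the homomorphisms $\log|\chi|_p:\Gamma\to\mathbb R$, where $\chi$ runs over the diagonal characters. Let $\mathfrak u_p$ be the smallest invariant ideal of $\mathfrak n\otimes\mathbb Q_p$ whose quotient has no nonzero weight. It vanishes for almost all $p$.

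**Theorem C.** *The group $\Gamma$ is of type $F_n$ iff it is of type $FP_n$ iff $(T_n)$ holds, where $\Omega_j$ consists of the weights of the $H_j(\mathfrak u_p)$ for all primes $p$.*

The appendix states the results on $C_n$ and $CP_n$ that we quote.

Concerning notation: homology of a group always means homology of the underlying discrete group, with integer coefficients unless others are shown. Continuous homology is written $H^{\rm cts}_*$.

## 1. Length-bounded homology

### 1.1 Basic constructions

Fix $A=\mathbb Z^d$ and put $E=A\otimes\mathbb R$.

**Definition 1.1.1.** A *graded group* is a product $U=\prod_p\exp\mathfrak u_p$ over finitely many primes, where $\mathfrak u_p$ is a finite-dimensional nilpotent Lie algebra over $\mathbb Q_p$, graded by $\operatorname{Hom}(A,\mathbb Z\log p)\subset E^*$. An element $a\in A$ acts on the space of weight $\alpha$ by the scalar $e^{-\alpha(a)}\in p^{\mathbb Z}$, whose $p$-adic absolute value is $e^{\alpha(a)}$.

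We put $G=U\rtimes A$, $\mathfrak u=\bigoplus\mathfrak u_p$, and $H_j(\mathfrak u)=\bigoplus H_j(\mathfrak u_p;\mathbb Q_p)$ for $j\ge1$. We call $U$ *positive* if some $v\in E$ has $\alpha(v)>0$ for all weights $\alpha$ of $\mathfrak u$.

Each weight is a positive multiple of an integral linear form. Hence a finite system of sign conditions on weights which has a solution in $E$ has one in $A$. Also, each weight of $\mathfrak u$ is a nonempty sum of weights of $H_1(\mathfrak u)$.

For a subspace $L\subset E^*$, let $U_L$ be the subgroup whose Lie algebra is the sum of the weight spaces with weight in $L$. Let $U^L$ be the subgroup generated by the exponentials of all the other weight spaces. These spaces generate an ideal, so $U^L$ is a graded normal subgroup. All weights of $U/U^L$ lie in $L$. We write
$$I_L=\ker\big(\mathbb Z[U]\to\mathbb Z[U/U^L]\big).$$

Choose a basis $X_1,\dots,X_m$ of weight vectors, with $X_k\in\mathfrak u_{p_k}$ of weight $\alpha_k$, such that $[\mathfrak u,X_k]$ lies in the span of the later vectors. We can arrange that a given graded ideal is spanned by a final segment. Each $u\in U$ is uniquely of the form $\exp(t_1X_1)\cdots\exp(t_mX_m)$. The $k$th coordinate of a product is $s_k+t_k+f_k(s,t)$. Here $f_k$ is a polynomial in the earlier coordinates, without constant term and homogeneous of weight $\alpha_k$.

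At a point $x\in E$ we measure the length of $u$ by the numbers $\log|t_k|-\alpha_k(x)$. A bound $c\in\prod_k\mathbb Z\log p_k$ on these numbers defines the set
$$U^c_x=\{u:\ |t_k|\le e^{\alpha_k(x)+c_k}\text{ for all }k\}. \tag{1.1.2}$$
Suppose each $c_k$ is large enough in terms of the earlier ones. Then homogeneity and the ultrametric inequality show that $U_x^c$ is closed under multiplication for every $x$, so it is a compact open subgroup. We use only such $c$. They form a directed set, and $\bigcup_cU_x^c=U$.

Cut $E$ into compact convex cells by the hyperplanes on which a coordinate is an integer, or a nonzero weight of some $\Lambda^*\mathfrak u_p$ takes a value in $\mathbb Z\log p$. There are finitely many $A$-orbits of cells. We keep this cell structure when passing to subgroups and quotients of $U$.

The group $U_x^c$ has a constant value $U_\sigma^c$ on the interior of a cell $\sigma$. It can only increase on passing to a face, and $aU^c_\sigma a^{-1}=U^c_{\sigma+a}$.

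We use two kinds of coefficients $T$. The first is $T_\sigma=\mathbb Z$, for which we set $w=0$. The second is attached to a weight $w$ of $\Lambda^*\mathfrak u_p$:
$$T^w_\sigma=\mathbb Q_p/\{t:|t|\le e^{w(x)+b}\},\qquad x\text{ interior to }\sigma .$$
Here $b\in\mathbb Z\log p$ is treated as an extra coordinate of $c$. The group $A$ acts on $\mathbb Q_p$ with weight $w$, and $U$ acts trivially.

**Definition 1.1.3.** The *length-bounded complex* of $U$ is
$$C_i^c(U;T)=\bigoplus_{\dim\sigma=i}\mathbb Z[U/U_\sigma^c]\otimes T_\sigma ,$$
with the boundary induced from $E$. We write its generators as $[u,t,\sigma]$ and its homology as $\mathcal H_i^c(U;T)$. Reduced homology with $T=\mathbb Z$ is written $\widetilde{\mathcal H}_i^c(U)$.

These are $G$-modules in which every element has an open stabilizer. They form direct systems in $c$.

Let $\mathcal J$ be a set of two-sided ideals of $\mathbb Z[U]$. A direct system $(M^c)$ of $U$-modules is *$\mathcal J$-negligible* if there is a finite product $J$ of members of $\mathcal J$ with the following property: for each $c$, the image of $M^c$ in some later $M^{c'}$ is killed by $J$. If we may take the empty product $J=\mathbb Z[U]$, the system is *essentially zero*.

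Negligible systems are closed under subsystems, quotients and extensions. Negligibility is also preserved by *interleaving*, that is, by isomorphism of ind-objects. A change of basis changes the coordinates by homogeneous polynomials. The resulting families (1.1.2) are therefore mutually cofinal, uniformly in $x$, and give interleaved complexes. So we may change the basis freely.

**Lemma 1.1.4.** *If $M$ is $\mathcal J$-negligible and $M/JM$ is essentially zero for every $J\in\mathcal J$, then $M$ is essentially zero.*

*Proof.* Let $J_1\cdots J_s$ be the product in the definition. The module $M^c$ maps into $J_1M^{c_1}$ for some $c_1$, then into $J_1J_2M^{c_2}$, and eventually into $J_1\cdots J_sM^{c_s}$. This last module maps to zero further on. //

**Lemma 1.1.5 (Sliding).** *Let $v\in A$ satisfy $w(v)\ge0$ and $\alpha(v)\ge0$ for all weights $\alpha$ of $\mathfrak u$. Then $S_v[u,t,\sigma]=[u,t,\sigma+v]$ defines a chain map of $C^c(U;T)$. It is homotopic to the identity by a homotopy preserving every subcomplex $C^c(U_L;T)$. Consequently:*

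1. *if $w(v)>0$, then $\mathcal H^c_*(U;T^w)=0$;*
2. *if $U$ is positive, then $\widetilde{\mathcal H}^c_*(U)=0$.*

*Proof.* Assign to $\sigma$ the intersection of all closed half-spaces of the arrangement which contain both $\sigma$ and $\sigma+v$. This is an acyclic carrier, so it carries a chain homotopy $D$ on $C_*(E)$ from the identity to translation by $v$.

For a cell $\tau$ in the carrier of $\sigma$, the hypothesis gives $U^c_\tau\supset U^c_\sigma$, and $T_\tau$ is a quotient of $T_\sigma$. Thus $S_v$ and the homotopy $[u,t,\sigma]\mapsto[u,t,D\sigma]$ are well defined.

In (1), a power of $S_v$ kills any given chain. In (2), choose $v$ with all $\alpha(v)>0$. A power of $S_v$ then moves any given chain into the copy of $C_*(E)$ spanned by the identity cosets. //

**Proposition 1.1.7.** *$G$ is of type $CP_n$ iff $\widetilde{\mathcal H}_i(U)$ is essentially zero for all $i<n$.*

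*Proof.* The complex $C^c(U;\mathbb Z)$ is the cellular chain complex of
$$X^c=(U\times E)/\!\sim,\qquad (u,x)\sim(uh,x)\quad\text{for }h\in U^c_x .$$
The group $G$ acts on $X^c$ with compact open stabilizers and finitely many orbits of cells. Every finite subcomplex of $X^c$ eventually maps into the contractible subcomplex $\{1\}\times E$. So the mapping telescope of a cofinal sequence of the $X^c$ is contractible. Apply Theorem A.1 to its filtration by finite telescopes. //

### 1.2 The Serre spectral sequence

Let $W\rightarrowtail U\twoheadrightarrow Q$ be an extension of graded groups, with Lie algebras $\mathfrak w,\mathfrak u,\mathfrak q$. Use a basis in which $\mathfrak w$ is a final segment. Then $W$ carries the induced lengths and $Q$ the quotient lengths: $W^c_\sigma=W\cap U^c_\sigma$ and $Q^c_\sigma=U^c_\sigma/W^c_\sigma$. We first compare the bounded and unbounded homology of the kernel.

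**Lemma 1.2.1.** *Let $K=\prod K_p$ be a compact open subgroup of $W$, and let $j\ge1$. There is a homomorphism*
$$H_j(\mathfrak w)\to H_j(W,K)$$
*with compact open kernel and finite cokernel. It is natural for inclusions of such subgroups and for continuous automorphisms of $W$.*

*Proof.* The group $W$ is the rationalization of the nilpotent group $K$. By [HMR], $H_*(W,K;\mathbb Q)=0$ and the reduced integral homology of $W$ is a rational vector space. Likewise $K_p$ is acyclic modulo every prime other than $p$. Hence
$$H_j(W,K)\cong H_{j+1}(W,K;\mathbb Q/\mathbb Z)\cong H_j(K;\mathbb Q/\mathbb Z)\cong\bigoplus_pH_j(K_p;\mathbb Q_p/\mathbb Z_p).$$

With coefficients in a finite abelian $p$-group, the discrete and continuous homology of $K_p$ agree. This holds for $\mathbb Z_p$ because $\mathbb Z_p/\mathbb Z$ is uniquely $p$-divisible. It follows for $K_p$ by comparing Serre spectral sequences along a central series with factors $\mathbb Z_p$.

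The modules $H_*^{\rm cts}(K_p;\mathbb Z_p)$ are finitely generated. So the universal coefficient theorem gives a natural injection
$$H_j^{\rm cts}(K_p;\mathbb Z_p)\otimes\mathbb Q_p/\mathbb Z_p\rightarrowtail H_j(K_p;\mathbb Q_p/\mathbb Z_p)$$
with finite cokernel.

Finally, Lazard's theorem [La, V.2.4] identifies $H^j_{\rm cts}(K_p;\mathbb Q_p)$ naturally with the $K_p$-invariants of $H^j(\mathfrak w_p)$. The action of $K_p$ is trivial, since it is given by exponentials of inner derivations. Dually, $H_j^{\rm cts}(K_p;\mathbb Z_p)\otimes\mathbb Q_p=H_j(\mathfrak w_p)$. //

**Theorem 1.2.2 (Serre spectral sequence).** *Suppose $Q$ is positive. There are direct systems $\mathbf H_m$ of $Q$-modules and two spectral sequences of such systems,*
$$H_s\big(W;\widetilde{\mathcal H}_i(U)\big)\Rightarrow\mathbf H_{s+i}, \tag{1.2.3}$$
$$E^1_{ij}\Rightarrow\mathbf H_{i+j-1}\qquad(i\ge0,\ j\ge1). \tag{1.2.4}$$
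*The row $(E^1_{*j},d^1)$ has a finite filtration. One of its quotients is essentially zero. The others are interleaved with the complexes $C(Q;T^w)$, where $w$ runs over the weights of $H_j(\mathfrak w)$ with multiplicity.*

*Proof.* Let $R^c$ be the kernel of the surjection $C^c(U;\mathbb Z)\to C^c(Q;\mathbb Z)$. By Lemma 1.1.5(2), its homology is $\widetilde{\mathcal H}^c_*(U)$. Let $\mathbf H^c_*$ be the hyperhomology of $W$ with coefficients in $R^c$. One of the two hyperhomology spectral sequences is (1.2.3).

The summand of $R^c$ at $\sigma$ is induced from the $WU^c_\sigma$-module $\ker(\mathbb Z[W/W^c_\sigma]\to\mathbb Z)$. The $(j-1)$st homology of $W$ with coefficients in that module is $H_j(W,W^c_\sigma)$. So the other spectral sequence is (1.2.4), with
$$E^1_{ij}=\bigoplus_{\dim\sigma=i}\mathbb Z[Q]\otimes_{Q^c_\sigma}H_j(W,W^c_\sigma).$$

Put $V=H_j(\mathfrak w)$. By Lemma 1.2.1, $H_j(W,W_\sigma^c)$ contains $V/V_\sigma^c$ with finite index, where $V_\sigma^c$ is compact open and $aV^c_\sigma=V^c_{\sigma+a}$. Since $\varinjlim_cH_j(W,W^c_\sigma)=0$, the $V^c_\sigma$ exhaust $V$, and each finite cokernel eventually maps to zero. Both statements are uniform in $\sigma$, because there are finitely many $A$-orbits of cells. The cokernels therefore give an essentially zero quotient of the row.

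The group $U$ acts unipotently on $V$. Choose a graded $U$-invariant flag whose quotients are lines $\mathbb Q_p$ with trivial action, and use it to filter each $V/V^c_\sigma$. A line of weight $w$ contributes the complex
$$\bigoplus_\sigma\mathbb Z[Q/Q^c_\sigma]\otimes\mathbb Q_p/B^c_\sigma .$$
Here the $B^c_\sigma$ are compact open subgroups which are $A$-equivariant in $\sigma$ and exhaust $\mathbb Q_p$. The balls defining $T^w$ have the same properties. By finiteness of the set of orbits, the two families are mutually cofinal, uniformly in $\sigma$. This gives the interleaving. //

The weights in this theorem are related to those of $H_*(\mathfrak u)$ as follows.

**Lemma 1.2.5.** *For $j\ge1$, each weight of $H_j(\mathfrak w)$ has the form $w+s$, where $w\in\Omega_1\cup\dots\cup\Omega_j$ and $s$ is a sum, possibly empty, of weights of $\mathfrak q$.*

*Proof.* Work with one prime at a time and induct on $j$. Since $\mathfrak q$ acts nilpotently, $H_j(\mathfrak w)$ is generated by homogeneous lifts of its coinvariants. So it suffices to treat a weight of $H_0(\mathfrak q;H_j(\mathfrak w))$.

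By the Hochschild–Serre spectral sequence, such a weight occurs either in $H_j(\mathfrak u)$ or in $H_r(\mathfrak q;H_{j+1-r}(\mathfrak w))$ for some $r\ge2$. If $r\le j$, the inductive hypothesis applies. If $r=j+1$, the weight is a nonempty sum of weights of $H_1(\mathfrak q)$, and these belong to $\Omega_1$. //

### 1.3 Analysis of the action on homology

Theorem 1.2.2 gives information only about coinvariants. To recover the homology itself we need a nilpotence statement. Let $\mathcal L_i$ be the finite set of subspaces of $E^*$ of dimension at most $i$ which are spanned by weights of $\mathfrak u$. It includes the zero subspace.

**Theorem 1.3.1.** *For every graded group $U$ and all $c$ and $T$, the module $\mathcal H^c_i(U;T)$ is killed by $\prod_{L\in\mathcal L_i}I_L$. It vanishes if $i$ exceeds the dimension of the span of the weights of $\mathfrak u$.*

*Proof.* We begin by choosing coset representatives. Suppose the $k$th coordinate of $U^c_\sigma$ ranges over $p^\nu\mathbb Z_p$. Call $t_k$ *reduced* at $\sigma$ if it is a finite sum $\sum_{l<\nu}d_lp^l$ with digits $0\le d_l<p$.

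Right multiplication by $\exp(sX_k)$ adds $s$ to the $k$th coordinate and does not change the earlier ones. Reducing the coordinates in order, we find that each coset $uU^c_\sigma$ has a unique representative with all coordinates reduced. If $u\in U_L$, that representative lies in $U_L$.

Now fix an element $u$ whose coordinates have finite expansions. Put
$$\operatorname{supp}u=\{k:t_k\ne0\},\qquad L_u=\operatorname{span}\{\alpha_k:k\in\operatorname{supp}u\}.$$
The cells at which $u$ is not reduced form a subcomplex
$$Y_u=\bigcup_{k\in\operatorname{supp}u}\{\alpha_k\ge h_k\},$$
where $h_k\in\mathbb Z\log p_k$ is determined by $c_k$ and the top digit of $t_k$.

When $u$ is reduced at a face, the first coordinate that changes loses a nonzero digit. So we may filter $C^c(U;T)$ by the vector in $\mathbb N^m$ which counts the nonzero digits of each coordinate, ordered lexicographically. This is a well-ordered filtration, and its associated graded complex is $\bigoplus_uC_*(E,Y_u;T)$.

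**Claim 1.3.2.** *The homology of $C_*(E,Y_u;T)$ is concentrated in degree $\dim L_u$.*

*Proof.* Suppose first that there is a $v\in A$ for which $w(v)$ and the $\alpha_k(v)$, $k\in\operatorname{supp}u$, are nonnegative and not all zero. The homotopy of Lemma 1.1.5 is defined on $C_*(E,Y_u;T)$. A power of $S_v$ either moves a given chain into $Y_u$ or kills its coefficients. So the complex is acyclic.

Otherwise $w\in L_u$, and for every $h$ the open convex set
$$P_h=\{x:\ w(x)<h,\ \ \alpha_k(x)<h_k\text{ for }k\in\operatorname{supp}u\}$$
is bounded modulo $L_u^\perp$. In particular it is empty for $h\ll0$. When it is nonempty, the pair $(E,E\setminus P_h)$ has the homotopy type of a disc of dimension $\dim L_u$ relative to its boundary.

For $T=\mathbb Z$ this proves the claim, on taking $h>0$. For $T=T^w$, filter the coefficients by the images of the groups $p^{-l}\mathbb Z_p$. The quotients are the complexes $C_*(E,E\setminus P_h;\mathbb F_p)$ with $h\in\mathbb Z\log p$. The filtration is exhaustive and bounded below, so the claim follows. //

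The second assertion of the theorem is now immediate. For the first, let
$$C'=\sum_{L\in\mathcal L_i}C^c(U_L;T).$$
This subcomplex is spanned by the reduced generators with $\dim L_u\le i$. By the claim, $H_i(C^c(U;T)/C')=0$. Hence $H_i(C')$ maps onto $M=\mathcal H^c_i(U;T)$.

List $\mathcal L_i$ as $L_1,\dots,L_s$ in order of dimension. Choose $a_l\in A\cap L_l^\perp$ such that $\gamma(a_l)\ne0$ for every weight $\gamma\notin L_l$ of $\mathfrak u$. The partial sums filter $C'$ by $A$-subcomplexes, with quotients
$$C^c(U_{L_l};T)\Big/\sum_{L\in\mathcal L_i,\ L\subsetneq L_l}C^c(U_L;T).$$

Apply Lemma 1.1.5 to $U_{L_l}$. If $w\notin L_l$, sliding along some $v\in L_l^\perp$ with $w(v)>0$ shows that this quotient is acyclic. If $w\in L_l$, then $a_l$ acts on it as $S_{a_l}$, hence trivially on its homology. Therefore
$$(a_1-1)\cdots(a_s-1)M=0. \tag{1.3.3}$$

We now use Mautner's argument [Ma]. In a $G$-module with open stabilizers, let $z$ be fixed by $a_l$. Let $g$ be the exponential of a vector whose weight lies outside $L_l$. For a suitable integer $r$, the element $a_l^{-r}ga_l^r$ is close enough to $1$ to fix $z$. Then $gz=z$. Thus $z$ is fixed by $U^{L_l}$.

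Put $M_0=0$, and let $M_l/M_{l-1}$ be the $U^{L_l}$-invariants of $M/M_{l-1}$. These are $G$-submodules, since $U^{L_l}$ is normal in $G$. Starting from (1.3.3), the preceding paragraph shows inductively that
$$(a_{l+1}-1)\cdots(a_s-1)M\subset M_l.$$
Hence $M_s=M$. Since $I_{L_l}M_l\subset M_{l-1}$, we obtain $I_{L_1}\cdots I_{L_s}M=0$. //

## 2. Finiteness properties

### 2.1 Vanishing of the obstruction

**Theorem 2.1.1.** *If $(T_n)$ holds, then $\widetilde{\mathcal H}_i(U)$ is essentially zero for all $i<n$.*

*Proof.* By induction on $n$ we may assume the result for $i<n-1$. Put $M=\widetilde{\mathcal H}_{n-1}(U)$. By Theorem 1.3.1 and Lemma 1.1.4, it suffices to prove the following.

**Claim 2.1.2.** *The system $M/I_LM$ is essentially zero for every subspace $L\subset E^*$ with $\dim L\le n-1$.*

We induct on $\dim L$. Put $W=U^L$, $Q=U/W$ and $\mathcal J=\{I_{L'}:L'\subsetneq L\}$.

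The weights of $H_1(\mathfrak q)$ lie in $\Omega_1\cap L$. If $0$ were in the convex hull of this set, Carathéodory's theorem would put it in the convex hull of at most $\dim L+1\le n$ elements. This contradicts $(T_n)$ with $j=1$. So $Q$ is positive, and Theorem 1.2.2 applies.

We show that $\mathcal H_i(Q;T^{w'})$ is $\mathcal J$-negligible whenever $i+j=n$, $j\ge1$, and $w'$ is a weight of $H_j(\mathfrak w)$. If $i<\dim L$, this is Theorem 1.3.1 applied to $Q$.

Suppose instead that $i\ge\dim L$. Let $\mathcal C$ be the convex cone generated by $\Omega_1\cap L$. By Lemma 1.2.5, $w'=w+s$ with $s\in\mathcal C$ and $w\in\Omega_{j'}$ for some $1\le j'\le j$.

If $-w'$ belonged to $\mathcal C$, so would $-w=-w'+s$. Then $-w$ would be a positive combination of $k\le\dim L\le i$ elements of $\Omega_1$. As $j'+k\le n$, this contradicts $(T_n)$.

Hence $-w'\notin\mathcal C$. By Farkas' lemma there is a $v\in A$ on which $\mathcal C$ is nonnegative and $w'$ is positive. Lemma 1.1.5(1) now gives $\mathcal H_i(Q;T^{w'})=0$.

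It follows from (1.2.4) that $\mathbf H_{n-1}$ is $\mathcal J$-negligible. In (1.2.3), all terms with $i<n-1$ are essentially zero. So the edge map
$$M/I_LM=H_0(W;M)\to\mathbf H_{n-1}$$
has essentially zero kernel, and $M/I_LM$ is $\mathcal J$-negligible.

For $L'\subsetneq L$ we have $I_{L'}\supset I_L$, and $M/I_{L'}M$ is essentially zero by induction. Lemma 1.1.4, applied to $M/I_LM$, proves the claim and the theorem. //

### 2.2 Non-vanishing of the obstruction

**Theorem 2.2.1.** *If $(T_n)$ fails, then $\widetilde{\mathcal H}_i(U)$ is not essentially zero for some $i<n$.*

*Proof.* Take a relation (0.1); in this proof $\alpha_1,\dots,\alpha_k$ denote the weights occurring in it. By Carathéodory's theorem we may assume that they are linearly independent. Let $L$ be their span.

Choose an abelian graded quotient $Q=Q_1\times\dots\times Q_k$ of $U$, where $Q_l$ is a line of weight $\alpha_l$. Let $W$ be the kernel. The group $Q$ is positive.

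By the Hochschild–Serre spectral sequence, $w$ is the sum of some of the $\alpha_l$ and a weight $w'$ of $H_{j'}(\mathfrak w)$, with $j'\le j$. Thus
$$-w'=\sum_l\mu_l\alpha_l\quad\text{with all }\mu_l>0. \tag{2.2.2}$$
We have $j'\ge1$. Indeed $w'\ne0$ if $k>0$, and $j'=j$ if $k=0$.

Let $J\subset\mathbb Z[Q]$ be the ideal generated by the elements
$$\xi=(g_1-1)\cdots(g_k-1),\qquad g_l\in Q_l.$$
For $k=0$ it is the unit ideal. Below, "negligible" means $\{J\}$-negligible.

By Theorem 1.3.1, $J$ kills $\mathcal H_i(Q;T)$ for every $T$ and every $i\ne k$. So, modulo negligible systems, the $E^2$-term of (1.2.4) is concentrated in column $k$. For the same reason, the filtration of row $j'$ exhibits $\mathcal H_k(Q;T^{w'})$ as a subquotient of $\mathbf H_{k+j'-1}$ modulo negligible systems.

If the theorem were false, (1.2.3) would make $\mathbf H_{k+j'-1}$ essentially zero, because $k+j'\le n$. It is therefore enough to show that $\mathcal H_k(Q;T^{w'})$ is not negligible. We use cycles in a product of trees, in the manner of [Å].

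The coefficients $\mathbb Z[Q/Q^c_\sigma]\otimes T^{w'}_\sigma$ are constant along the fibres of $E\to E/L^\perp\cong\mathbb R^k$. So we may compute their homology on $\mathbb R^k$, with the cells cut out by the $\alpha_l$ and $w'$. There are then no boundaries in degree $k$.

For $\xi$ as above and $t\in\mathbb Q_p$, put
$$z=\sum_\sigma\xi\cdot[1,t,\sigma],$$
where the sum is over all coherently oriented $k$-cells. A term vanishes if $w'$ or some $\alpha_l$ is large enough on $\sigma$. By (2.2.2), the remaining cells lie in a bounded simplex. Thus $z$ is a finite cycle at every level $c$.

Given $r\ge0$ and $c'\ge c$, fix a cell $\sigma$. Choose each $g_l$ to have order greater than $r+1$ modulo $Q^{c'}_\sigma$, and choose $t$ to be nonzero in $T^{w'}_\sigma$ at level $c'$. The coefficient of $\xi^rz$ at $\sigma$ is $\xi^{r+1}\otimes t$. Its component at the coset of $(g_1\cdots g_k)^{r+1}$ is $t\neq0$. So $J^r$ does not kill the image of $\mathcal H^c_k$ in $\mathcal H_k^{c'}$. //

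### 2.3 Compactness properties and discrete groups

*Proof of Theorem A.* Proposition 1.1.7 and Theorems 2.1.1 and 2.2.1 show that $CP_n$ is equivalent to $(T_n)$. By Theorem A.2(1), it remains to check that $(T_2)$ implies compact presentability.

Put $U_p=\exp\mathfrak u_p$. Each $U_p\rtimes A$ is cocompact in a split group $U_p\rtimes(\mathbb Q_p^\times)^d$, so it is compactly presented by Theorem A.4. The group $G$ is obtained by amalgamating these groups over $A$ and making $U_p$ commute with $U_q$ for $p\ne q$.

It suffices to impose this commutation on exponentials of vectors with weights in $\Omega_1$, since these generate. By $(T_2)$, any two such weights are both negative on some $a\in A$. So each required relation is conjugate to a commutation relation between elements of fixed compact open subgroups. This gives a compact presentation. //

*Proof of Theorem B.* By Theorem A.5, it is enough to decide $C_n$ and $CP_n$ for each $\mathbf G(K_v)$. This group contains $\mathbf U_v(K_v)\rtimes\mathbf T_v(K_v)$ as a closed cocompact subgroup [BT, §9].

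The values at $p$ of the cocharacters of $\mathbf T_v$ form a cocompact lattice $A$ in $\mathbf T_v(K_v)$. It acts on the weight spaces by powers of $p$, as in Definition 1.1.1. The resulting weights are the characters multiplied by $-\log p$, which does not affect $(T_n)$. Now apply Theorems A and A.2(2). //

*Proof of Theorem C.* A nilpotent-by-abelian solvable minimax group has, up to finite index, a nilpotent supplement to its nilpotent normal subgroup [LR, §10.4]. So we may assume $\Gamma=NC$ with $C$ finitely generated nilpotent.

Passing to finite index again, we may assume that $C$ has connected Zariski closure. Then $\mathfrak n\otimes\overline{\mathbb Q}_p$ is a sum of generalized eigenspaces for $C$. Grouping these by weight gives a grading of $\mathfrak n\otimes\mathbb Q_p$, and $\mathfrak u_p$ is generated by the spaces of nonzero weight. We may also assume that the weights at $p$ take values in $\mathbb Z\log p$. Thus $U=\prod\exp\mathfrak u_p$ is a graded group for $A=\Gamma/N$.

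We pass from $\Gamma$ to $U\rtimes A$ in four steps. Each preserves both $C_n$ and $CP_n$, in both directions.

(i) The surjection $N\rtimes C\to\Gamma$ has kernel isomorphic to $N\cap C$. This kernel is finitely generated nilpotent, hence of type $F_\infty$. So we may replace $\Gamma$ by $N\rtimes C$.

(ii) Let $\overline N$ be the closure of $N$ in $\prod_p\exp(\mathfrak n\otimes\mathbb Q_p)$, the product being over the finitely many primes in the denominators of $\Gamma$. It is an open subgroup. The intersection of $N$ with a compact open subgroup has bounded denominators, so it is finitely generated nilpotent. By Corollary A.3 we may pass to $\overline N\rtimes C$.

(iii) Write the action of $g\in C$ as $s(g)\kappa(g)$, where $s(g)$ is the scalar action of Definition 1.1.1. At each prime, $\kappa(C)$ is finitely generated and triangularizable, with eigenvalues of absolute value $1$. So it has compact closure $D$.

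Since $\overline N$ is open and $C$-invariant, it contains $U$. The group $N$ is generated by the $C$-conjugates of a finite set, and $C$ acts through $D$ modulo $U$. A compact subset of a unipotent $p$-adic group generates a relatively compact subgroup, so $\overline N/U$ is compact. We may therefore pass to $U\rtimes C$.

(iv) Let $D\times C$ act on $U$, with $C$ now acting through $s$. The group $U\rtimes(D\times C)$ contains two closed cocompact subgroups: the original $U\rtimes C$, embedded by $g\mapsto(\kappa(g),g)$, and $U\rtimes_sC$.

The latter acts on the telescope of Proposition 1.1.7 through $U\rtimes A$. Its stabilizers are products of compact groups with $N\cap C$. By Theorem A.1 it has the same compactness properties as $U\rtimes A$.

Theorem A completes the proof. //

### 2.4 Examples and a question

Checking $(T_n)$ requires only the homology of a finite-dimensional Lie algebra and finitely many linear inequalities.

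**Example 2.4.1.** Let $\mathfrak u$ consist of the strictly upper triangular matrices of size $m+1$, with simple roots $\alpha_1,\dots,\alpha_m$. Grade it so that the only relation among them is $\sum\alpha_l=0$.

By Kostant's theorem [Ko], each weight of $H_j(\mathfrak u)$ is a positive combination of at most $j$ simple roots. A relation (0.1) must involve all $m$ of them. So $(T_{m-1})$ holds and $(T_m)$ fails. This recovers the theorem of Abels and Brown [AB].

**Example 2.4.2.** Let $N$ be the group of unitriangular $5\times5$ matrices over $\mathbb Z[1/p]$, modulo its centre. Let $A\cong\mathbb Z^3$ be the group of diagonal matrices with entries in $p^{\mathbb Z}$, modulo scalars, on which
$$3\alpha_1+\alpha_2+\alpha_3+\alpha_4=0.$$

Any three of the $\alpha_l$ are independent, so the $3$-tameness condition holds. In a sum of distinct positive roots, the coefficient of $\alpha_1$ exceeds that of $\alpha_2$ by at most one. So zero is not a weight of $H_j(\mathfrak u)$ for any $j\ge1$.

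On the other hand, the centre that we removed contributes the weight $w=\alpha_1+\dots+\alpha_4$ to $H_2(\mathfrak u)$, and $w+2\alpha_1=0$. By Theorem A and Corollary A.3, the group $N\rtimes A$ is finitely presented but not of type $FP_3$. Thus the direct extensions of Abels' two conditions do not suffice for $n=3$.

Over the reals, finiteness is automatic and the corresponding issue is polynomial growth of fillings. Cornulier and Tessera [CT] show that Abels' conditions govern the Dehn function in that setting. Our proof does not address the following question, since the filtration in Theorem 1.3.1 comes with no polynomial estimate.

**Question 2.4.3.** Let $U$ be a simply connected nilpotent Lie group with a diagonalizable action of $\mathbb R^d$, such that $0\notin\Omega_1$. Is $(T_n)$ equivalent to polynomial filling inequalities in $U\rtimes\mathbb R^d$ for integral cycles of all dimensions less than $n$?

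## Appendix. Compactness properties

The properties $C_n$ and $CP_n$ of locally compact groups were introduced in [AT]. For discrete groups they are $F_n$ and $FP_n$. We use the following known results.

**Theorem A.1** (Brown's criterion; [Br], [AT]). *Let a totally disconnected locally compact group $G$ act cellularly on a contractible complex, with open cell stabilizers which are of type $C_r$ for all $r$. Suppose the complex is a directed union of invariant subcomplexes, each with finitely many orbits of cells. Then $G$ is of type $CP_n$ iff the reduced homology of these subcomplexes is essentially zero in degrees less than $n$. It is of type $C_n$ iff the corresponding statement holds for homotopy.*

**Theorem A.2** ([AT]).

1. *Both $C_1$ and $CP_1$ mean compact generation, and $C_2$ means compact presentability. For $n\ge2$, $C_n$ is equivalent to $C_2$ together with $CP_n$.*
2. *A closed cocompact subgroup has the same properties $C_n$ and $CP_n$ as the ambient group.*

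**Corollary A.3.** *Let $\Gamma$ be dense in a totally disconnected locally compact group $G$. Suppose $\Gamma\cap K$ is finitely generated nilpotent for some compact open subgroup $K$. Then $\Gamma$ is of type $F_n$, respectively $FP_n$, iff $G$ is of type $C_n$, respectively $CP_n$.*

*Proof.* Both groups act on the contractible complex of ordered tuples in $G/K$. They have the same orbits of cells, by density. The stabilizers are compact open in $G$, and finitely generated virtually nilpotent in $\Gamma$. Apply Theorem A.1 to both actions, with the same filtration. //

**Theorem A.4** ([Ab]). *The group of $\mathbb Q_p$-points of a connected split solvable group $\mathbf U\rtimes\mathbf T$ is compactly presented iff $0\notin\Omega_2$ and no closed segment with endpoints in $\Omega_1$ contains $0$.*

**Theorem A.5** ([T]). *An $S$-arithmetic subgroup of a linear algebraic group $\mathbf G$ over a number field $K$ is of type $F_n$, respectively $FP_n$, iff $\mathbf G(K_v)$ is of type $C_n$, respectively $CP_n$, for every finite $v\in S$.*
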